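\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\He}{\mathbb H}
\newcommand{\Ha}{\mathcal H}
\newcommand{\Sp}{\mathcal S}
\newcommand{\Le}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cf}{\mathbf c}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\LIP}{LIP}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\diam}{diam}
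\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Level sets of Lipschitz maps and the coarea formula\\ on metric measure spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the coarea formula for Lipschitz maps $f:X\to\R^k$, for all $k$, on every complete doubling metric measure space that supports a Poincar\'e inequality. Level sets are measured by the Hausdorff measure of codimension $k$, and the coarea factor is comparable to the Jacobian of the Cheeger differential. On length spaces and on Ahlfors regular spaces the factor is a function of that differential. Almost every level set has positive and finite densities, although it need not be rectifiable. The formula also holds on any set of finite Hausdorff measure that carries $k$ Alberti representations whose images under $f$ are independent.
\end{abstract}

\tableofcontents

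\section{Introduction}

\subsection{Motivation and main results}

The subject of this article is the size of the level sets of a Lipschitz map $f:X\to\R^k$, when $X$ is a metric space on which no implicit function theorem is available.

For $X=\R^n$, Federer's coarea formula expresses the integral of the measures of the level sets through the Jacobian of $f$. For an arbitrary $X$ one still has Eilenberg's inequality \cite[2.10.25]{Fed}, \cite{EH},
\begin{equation}\label{e:eilenberg}
\int^*_{\R^k}\Ha^{s-k}\big(E\cap f^{-1}(y)\big)\,dy\le C\,\LIP(f)^k\,\Ha^s(E),
\end{equation}
where $\LIP(f)$ is the Lipschitz constant. A bound from below has to produce mass on individual level sets, and the usual way to do so is to parametrize them. This succeeds when $X$ is rectifiable \cite{AK}. When $k=1$ one can instead regard the level sets as boundaries and use the theory of perimeter \cite{Amb,Mir}.

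For $k\ge2$ an obstruction appears already in the first Heisenberg group. Kozhevnikov \cite{Koz} showed that a level curve of a map in $C^1_H(\He^1,\R^2)$ with surjective differential can have zero or infinite $\Ha^2$ measure. He proved the coarea formula for maps of class $C^{1,\alpha}_H$ (see also \cite{MST}) and asked whether this additional regularity is needed. In Carnot groups, the sharp form of \eqref{e:eilenberg} is due to Magnani \cite{Mag1}. Equality was obtained in cases where the kernel of the differential splits the group \cite{Mag2,JNV1}, and a reverse inequality under the assumption that the level sets are lower Ahlfors regular \cite{Cor}. Recently Antonelli and Young \cite{AY} answered Kozhevnikov's question by proving the formula for Lipschitz maps $\He^n\to\R^{2n}$. Their proof uses the fact that the level sets are curves whose measure is governed by a symplectic area.

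We show that the coarea formula requires no group structure and no description of the level sets. Let $(X,d,\mu)$ be a \emph{PI space}, that is, a complete doubling space with a Poincar\'e inequality. Let $\Sp^{-k}$ be the spherical measure of codimension $k$, built from the gauge $\mu(B(z,r))/r^k$. Writing $\Lip f(x)$ for the pointwise Lipschitz constant, put
\begin{equation}\label{e:jac}
\Jac f(x)=\inf_{T\in GL_k(\R)}\frac{\Lip(Tf)(x)^k}{|\det T|}.
\end{equation}
In $\R^n$ this is the usual Jacobian. In a PI space it is positive, almost everywhere, exactly when the Cheeger differential $df(x)$ has rank $k$.

\begin{theorem}\label{t:main}
Let $(X,d,\mu)$ be a PI space and let $f:X\to\R^k$ be Lipschitz. There is a constant $C$, depending only on $k$ and on the doubling constant, such that the following properties hold.
\begin{enumerate}
\item There is a Borel function $\cf_f$ with $C^{-1}\Jac f\le\cf_f\le C\Jac f$ such that the \textsf{coarea formula}
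\begin{equation}\label{e:coarea}
\int_{\R^k}\Sp^{-k}\big(E\cap f^{-1}(y)\big)\,dy=\int_E\cf_f\,d\mu
\end{equation}
holds for every Borel set $E\subset X$ (Lemmas \ref{l:upper} and \ref{l:PI}, Proposition \ref{p:coarea}).
\item If $X$ is a length space, then $\cf_f(x)$ \textsf{depends only on $x$ and $df(x)$}. Almost everywhere on $\{\Jac f>0\}$ it is the reciprocal of the density $\Theta_f$ of Definition \ref{d:theta} (Proposition \ref{p:coarea}, Remark \ref{r:theta}).
\item If $\mu$ is Ahlfors $s$-regular, $s\ge k$, then 1 and 2 hold with $\Ha^{s-k}$ in place of $\Sp^{-k}$, and $X$ need not be a length space. The constant then also depends on the regularity constants.
\item For almost every $y$, the level set $\Sigma=f^{-1}(y)$ has \textsf{positive and finite densities}: at $\Sp^{-k}$-almost every $x\in\Sigma$,
\[
C^{-1}\le\liminf_{r\to0}\frac{r^k\,\Sp^{-k}(\Sigma\cap B(x,r))}{\mu(B(x,r))}\le\limsup_{r\to0}\frac{r^k\,\Sp^{-k}(\Sigma\cap B(x,r))}{\mu(B(x,r))}\le1
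\]
(Theorem \ref{t:fibres}).
\end{enumerate}
\end{theorem}

The examples of \cite{Koz} show that property 4 can fail for particular values of $y$. Thus rough level sets exist, but in every PI space they are exceptional.

The Poincar\'e inequality serves only to provide $k$ independent directions in which $f$ can be differentiated. Once these are given, no assumption on the space is needed. The directions may be described by Alberti representations, that is, by decompositions of a measure along fragments of Lipschitz curves (Definition \ref{d:alberti}).

\begin{theorem}\label{t:general}
Let $X$ be a complete separable metric space and $f:X\to\R^k$ a Lipschitz map. Let $s\ge k$ be real, and let $R\subset X$ be a Borel set with $\Ha^s(R)<\infty$. Suppose that $\Ha^s\res R$ has $k$ Alberti representations that are $f$-independent. Then the limit
\[
\Theta_f(x)=\lim_{\tau\to0}\ \limsup_{r\to0}\ \sup_{\substack{S\ni x\\ \diam S\le r}}\ \frac1{r^{s-k}}\int_{S\cap R}g_{\tau r}\big(f(z)-f(x)\big)\,d\Ha^s(z),
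\]
where $S$ is closed and $g_\rho$ is the Gaussian \eqref{e:thick}, exists in $(0,\infty)$ for $\Ha^s$-almost every $x\in R$. For every Borel set $E\subset R$,
\[
\int_{\R^k}\Ha^{s-k}\big(E\cap f^{-1}(y)\big)\,dy=\int_E\frac{d\Ha^s}{\Theta_f}.
\]
\end{theorem}

In particular the two sides of \eqref{e:eilenberg} vanish on the same Borel subsets of $R$. The hypothesis cannot be replaced by $\Jac f>0$, as a coordinate projection of the four-corner Cantor set shows. For $s=k$, Bate and Weigt \cite{BW} proved that the hypothesis makes $R$ rectifiable. For $s>k$ no such reduction is possible, and $s$ need not be an integer.

In sub-Riemannian geometry we obtain the exact coarea formula on equiregular manifolds, and on intrinsic $C^1$ submanifolds of codimension $\ell<n$ in $\He^n$ (Corollary \ref{c:SR}). For these submanifolds it was known when $k+\ell\le n$ \cite{JNV1,JNV2}. We treat Euclidean targets only.

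\subsection{Description and structure of the article}

Section \ref{s:basic} fixes the notation and proves the upper bound, which is standard. We also introduce there the \emph{thick level set} $\mu^\rho_y$, the measure $\mu$ weighted by a Gaussian of width $\rho$ in the variable $f-y$. If $\rho$ is a fixed small fraction of $r$, then inside $B(x,r)$ the thick level set through $x$ sees only the first order behaviour of $f$. The whole problem is to compare it with the true level set, \emph{at all small scales $r$ simultaneously}.

In Section \ref{s:subm} we define submersions by means of derivations with bounded divergence, a notion taken from \cite{Wea,DiM}. Both of our settings reduce to it. For Alberti representations the reduction consists in filling the gaps of the fragments, as in \cite{AM,Sch,DMR}. The Jacobian matrix $A$ of $f$ is merely measurable. We regularize it by the heat semigroup that the derivations generate, and the spectral theorem gives a square function estimate for the error. The idea that a square function controls the measure of typical level sets is due to Antonelli and Young \cite{AY}, who use a Dorronsoro theorem on $\He^n$. The estimate used here needs no geometry at all.

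Section \ref{s:flow} contains the main argument. We run the heat flow of $\R^k$ on the indicator functions of sets of levels, at the same time as the semigroup acts on $A$, and insert a small quadratic nonlinearity. The dissipation that it creates absorbs the terms that are linear in the oscillation of $A$. What remains is bounded by the square function, however many scales are involved. This device belongs to the family of heat flow and Bellman function arguments; compare \cite{BCT,PV}.

In Section \ref{s:metric} a covering argument turns this into a pointwise statement, valid for an arbitrary measure $\mu$ (Theorem \ref{t:fibres}). Its first assertion, the absolute continuity of the image measure, is the theorem of De Philippis and Rindler \cite{DR} in the form that solved Cheeger's conjecture \cite{DMR}. It comes out of our proof as the case of a single scale. The coarea formulas are deduced in Section \ref{s:coarea}. The appendix collects two facts on the differentiation of measures.

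\section{Basic notions and notation}\label{s:basic}

\subsection{Measures on level sets}

Metric spaces are complete and separable, and balls $B(x,r)$ are closed. For a set $S$ we put $B(S,r)=\{x:\dist(x,S)\le r\}$. The bounded Lipschitz functions on $X$ form the space $\LIP_b(X)$, and
\[
\Lip u(x)=\limsup_{z\to x}\frac{|u(z)-u(x)|}{d(z,x)},
\]
with the value $0$ at isolated points. Hausdorff measures carry no normalizing constant. The Lebesgue measure of $E\subset\R^k$ is $|E|$.

Throughout, $\mu$ is a Borel measure on $X$ that is finite on bounded sets, and $f:X\to\R^k$ is Lipschitz. All our statements are local, so after a truncation \emph{we assume that $f$ is bounded}.

\paragraph{Cells.} We treat two settings together. In each, a \emph{cell} is a pair $(S,r)$, where $S$ is a closed set and $r>0$, and it has a \emph{size} $\zeta(S,r)$.
\begin{itemize}
\item[(D)] The measure is doubling: $0<\mu(B(x,2r))\le K\mu(B(x,r))$ for all $x$ and $r$. The cells are the pairs $(B(z,r),r)$, and $\zeta(S,r)=\mu(S)/r^k$. We put $X'=X$.
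\item[(H)] The measure lies between two positive multiples of $\Ha^s\res X'$, where $X'\subset X$ is Borel and $s\ge k$. The cells are the pairs $(S,r)$ with $\diam S\le r$, and $\zeta(S,r)=r^{s-k}$.
\end{itemize}
Let $\sigma_\delta(E)$ be the infimum of $\sum\zeta(S_i,r_i)$ over the countable covers of $E$ by cells with $r_i<\delta$, and let $\sigma=\sup_\delta\sigma_\delta$. Thus $\sigma=\Sp^{-k}$ in (D) and $\sigma=\Ha^{s-k}$ in (H).

For $\eta>0$, the \emph{$\eta$-enlargement} of a cell $(S,r)$ is the cell $(S',(1+2\eta)r)$, where $S'$ is the concentric ball in (D) and $S'=B(S,\eta r)$ in (H). In both cases $S'\supset B(S,\eta r)$. For a fixed cell, the ratio of the two sizes tends to $1$ as $\eta\to0$. We say that the sizes are \emph{stable} if this convergence is uniform over all cells. This holds in (H). It holds in (D) when $X$ is a length space, by the annular decay of doubling measures \cite{Buc}.

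\begin{lemma}[upper bound]\label{l:upper}
In both settings there is a Borel function $\cf_f\le C\Jac f$ such that
\[
\int_{\R^k}\sigma\big(E\cap f^{-1}(y)\big)\,dy=\int_E\cf_f\,d\mu\qquad\text{for all Borel sets }E\subset X'.
\]
In (D) the constant depends only on $k$ and $K$. Moreover $\cf_{Tf}=|\det T|\,\cf_f$ almost everywhere for $T\in GL_k(\R)$.
\end{lemma}

\begin{proof}
A Borel set $E\subset X'$ can be covered by cells with $r_i<\delta$ and $\sum r_i^k\zeta(S_i,r_i)\le C\mu(E)+\delta$. In (H) this is the definition of $\Ha^s$. In (D) it follows from the $5r$-covering theorem, applied inside an open set that approximates $E$. Now $\sigma_\delta(E\cap f^{-1}(y))$ is at most the sum of the $\zeta(S_i,r_i)$ for which $y\in\overline{f(E\cap S_i)}$. Integrating and using Fatou's lemma, we get
\begin{equation}\label{e:upper}
\int^*\sigma\big(E\cap f^{-1}(y)\big)\,dy\le C\LIP(f|_E)^k\mu(E).
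\end{equation}
If $E$ is compact, $y\mapsto\sigma_\delta(E\cap f^{-1}(y))$ is upper semicontinuous, as one sees by slightly enlarging the cells of a cover. By \eqref{e:upper} and inner regularity, the integrand is measurable for all Borel $E$. The integral is therefore a measure in $E$, and it has a density $\cf_f$ with respect to $\mu$.

The set $\{\Lip f<a\}$ is a countable union of Borel sets on which $f$ is $a$-Lipschitz, so $\cf_f\le C(\Lip f)^k$ almost everywhere. The formula for $\cf_{Tf}$ is a change of variables in $\R^k$. Letting $T$ run through a countable dense set gives $\cf_f\le C\Jac f$.
\end{proof}

\paragraph{Thick level sets.} Let $p_t(y)=(4\pi t)^{-k/2}e^{-|y|^2/4t}$ be the heat kernel of $\R^k$, and let $P_t$ denote convolution with $p_t$. For $y\in\R^k$ and $\rho>0$ put
\begin{equation}\label{e:thick}
g_\rho=p_{2\rho^2},\qquad \mu_y^\rho(S)=\int_S g_\rho(f(x)-y)\,d\mu(x).
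\end{equation}
Note that $g_\rho\le\rho^{-k}$.

\begin{definition}\label{d:theta}
For a measure $\alpha$, a point $x$ and $\tau>0$ we set
\[
\Theta(\alpha,x)=\limsup\frac{\alpha(S)}{\zeta(S,r)},\qquad
\Theta_f^\tau(x)=\limsup\frac{\mu_{f(x)}^{\tau r}(S)}{\zeta(S,r)},\qquad
\Theta_f(x)=\lim_{\tau\to0}\Theta^\tau_f(x),
\]
the last one whenever the limit exists. The upper limits are taken over the cells $(S,r)$ with $x\in S$, as $r\to0$.
\end{definition}

\begin{remark}\label{r:theta}
For almost every $x$ there is $C_x<\infty$ such that $\mu(S)\le C_xr^k\zeta(S,r)$ for all cells containing $x$. This is trivial in (D), and in (H) it is the upper density bound for $\Ha^s$ \cite[2.10.19]{Fed}. At such a point $\Theta_f^\tau(x)$ is continuous in $\tau$. Since $g_1$ is Lipschitz, it also does not change when we add to $f$ a constant and a map that is $o(d(x,\cdot))$. Hence $\Theta_f(x)$ \emph{depends only on the first order behaviour of $f$ at $x$}.

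The supremum of $\mu^{\tau r}_{f(x)}(S)/\zeta(S,r)$ over the cells containing $x$ with $r<\delta$ is lower semicontinuous in $x$, again by enlarging cells. So the upper and lower limits of $\Theta^\tau_f$ as $\tau\to0$ are $\mu$-measurable.
\end{remark}

\subsection{Differentiability in PI spaces}

A space as in (D) is a \emph{PI space} if, for some $1<p<\infty$ and $C\ge1$, the mean oscillation of every Lipschitz function $u$ on every ball $B(x,r)$ is at most $Cr$ times the $L^p$ average of $\Lip u$ on $B(x,Cr)$.

\begin{theorem}[Cheeger \cite{Che}; for the last assertion see also \cite{FHK}]\label{t:cheeger}
Up to a null set, a PI space is a countable disjoint union of Borel sets $U$, each with a Lipschitz map $\phi:X\to\R^n$, where $n$ is uniformly bounded, such that the following holds. For every Lipschitz function $u$ and almost every $x\in U$ there is a unique linear form $du(x)$ with
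\[
u(z)-u(x)=du(x)\big(\phi(z)-\phi(x)\big)+o(d(z,x)).
\]
The norms $|\xi|_x=\Lip(\xi\circ\phi)(x)$ define a measurable bundle $T^*X$, and the operator $d$, defined on Lipschitz functions with compact support, is closable from $L^p(\mu)$ to $L^p(T^*X)$.
\end{theorem}

The differential obeys the chain rule, and $|du|=\Lip u$ almost everywhere. We write $TX$ for the dual bundle. The image of the unit ball of $T_xX$ under $df(x)$ is a symmetric convex set $\mathcal K_x\subset\R^k$, and $\Lip(Tf)(x)=\max\{|v|:v\in T\mathcal K_x\}$. Therefore $\Jac f(x)>0$ exactly when $\mathcal K_x$ has nonempty interior.

\section{Submersions}\label{s:subm}

\subsection{Frames}

\begin{definition}\label{d:frame}
A \emph{frame} on a metric space $Y$ consists of a finite Borel measure $\nu$ and linear maps $D_1,\dots,D_k:\LIP_b(Y)\to L^\infty(\nu)$ such that
\begin{enumerate}
\item $|D_iu|\le\LIP(u)$ almost everywhere;
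\item $D_i\big(\Phi(u_1,\dots,u_N)\big)=\sum_a\partial_a\Phi(u_1,\dots,u_N)\,D_iu_a$ for all smooth $\Phi$;
\item there are $b_i\in L^\infty(\nu)$ with $\int D_iu\,d\nu=\int b_iu\,d\nu$ for all $u$.
\end{enumerate}
The map $f$ is a \emph{$\Lambda$-submersion} on a Borel set $G\subset X$ if there are a space $Y$ containing $X$ isometrically, a bounded Lipschitz extension of $f$ to $Y$, and a frame on $Y$, such that $\mu\res G\ll\nu$ and the matrix
\[
A=(A_{il})=(D_if_l)
\]
is invertible with $\|A^{-1}\|\le\Lambda$ at $\mu$-almost every point of $G$. It is a \emph{submersion} on $R$ if $R$ is, up to a $\mu$-null set, a countable union of such sets $G$. The frame and $\Lambda$ may depend on $G$.
\end{definition}

\begin{lemma}[PI spaces]\label{l:PI}
Let $X$ be a PI space. Up to a null set, $\{\Jac f>0\}$ is a countable union of bounded Borel sets $G$ with the following property: for some $T\in GL_k(\R)$, the map $Tf$ is a $2$-submersion on $G$ and $\Lip(Tf)\le2\sqrt k$ on $G$. In particular $f$ is a submersion on $\{\Jac f>0\}$.
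\end{lemma}

\begin{proof}
If $\Jac f(x)>0$, John's theorem gives a rational matrix $T$ with $B(0,1)\subset T\mathcal K_x\subset B(0,2\sqrt k)$. After a countable decomposition, and after replacing $f$ by $Tf$, we may consider a bounded Borel set $G_0$ on which this holds with $T=\mathrm{Id}$. There are then measurable sections $V^0_i$ of $TX$, vanishing outside $G_0$, with $|V^0_i|\le1$ and $df_l(V_i^0)=\delta_{il}$ on $G_0$.

Let $q$ be the exponent conjugate to $p$. Since $d$ is closable and the spaces are reflexive, the domain of its adjoint is dense in $L^q(TX)$. By the Leibniz rule this domain is stable under multiplication by Lipschitz cutoff functions. So $V_i^0$ can be approximated in $L^q$ by sections $V_i$ for which
\[
\int du(V_i)\,d\mu=\int u\,h_i\,d\mu\qquad\text{for all }u\in\LIP_b(X),
\]
where $h_i\in L^q(\mu)$, and $V_i$ and $h_i$ have bounded support. For $\gamma>0$ put
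\[
w=\max_i\max\{\mathbf 1_{G_0},|V_i|,\gamma|h_i|\},\qquad\nu=w\mu,\qquad D_iu=du(V_i)/w .
\]
This is a frame on $X$, with $b_i=h_i/w$. Choose first the $V_i$ close to the $V_i^0$, and then $\gamma$ small. Outside a subset of $G_0$ of arbitrarily small measure we have $w\le1.1$ and $\|(df_l(V_i))-\mathrm{Id}\|\le0.1$, and hence $\|A^{-1}\|\le2$. A sequence of such choices exhausts $G_0$.
\end{proof}

A \emph{fragment} is a $1$-Lipschitz map $\gamma$ from a nonempty compact subset of $[0,1]$ to $X$. Fragments are topologized by the Hausdorff distance between their graphs. By a \emph{cone} we mean a set $\{v\in\R^k\setminus\{0\}:\langle v,\xi\rangle\ge|v|\}$ with $\xi\in\R^k$. Cones $\mathcal C_1,\dots,\mathcal C_k$ are \emph{independent} if every choice of vectors $v_i\in\mathcal C_i$ is a basis.

\begin{definition}[after \cite{Bat}]\label{d:alberti}
The measure $\mu\res R$ has $k$ \emph{$f$-independent Alberti representations} if $R$ is, up to a null set, a countable union of Borel sets $G$ with the following property. There are independent cones $\mathcal C_1,\dots,\mathcal C_k$ and finite Borel measures $\pi_1,\dots,\pi_k$ on the space of fragments such that
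\[
\mu\res G\ll\int\gamma_\#\Le^1\,d\pi_i(\gamma),
\]
and $(f\circ\gamma)'(t)\in\mathcal C_i$ for $\pi_i$-almost every $\gamma$ and almost every $t\in\gamma^{-1}(G)$.
\end{definition}

By Bate's theorem \cite{Bat}, the chart maps of every Lipschitz differentiability space have this property on their charts.

\begin{lemma}[Alberti representations]\label{l:alberti}
Under the condition of Definition \ref{d:alberti}, $f$ is a submersion on $R$.
\end{lemma}

\begin{proof}
Fix one of the sets $G$. Embed $X$ isometrically in a separable Banach space $\mathcal B$. Let $Y=\mathcal B\times\R$ with the maximum norm, identify $X$ with $X\times\{0\}$, and extend $f$ to $Y$. Extend a fragment $\gamma$ with domain $J$ to $[0,1]$, affinely on the gaps of $J$ and by constants at both ends, and put $\bar\gamma(t)=(\gamma(t),\dist(t,J))$. The curve $\bar\gamma$ is $1$-Lipschitz, depends continuously on $\gamma$, and lies in $X$ exactly for $t\in J$. Define
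\[
\nu=\sum_i\int\big(\bar\gamma_\#\Le^1+\delta_{\bar\gamma(0)}+\delta_{\bar\gamma(1)}\big)\,d\pi_i,\qquad
(D_iu)\,\nu=\int\bar\gamma_\#\big((u\circ\bar\gamma)'\Le^1\big)\,d\pi_i .
\]
The three properties of a frame follow from calculus in one variable. If $\xi_i$ defines $\mathcal C_i$, then on $G$
\[
\langle D_if,\xi_i\rangle\,\nu\ \ge\ \int\bar\gamma_\#\big(|(f\circ\bar\gamma)'|\Le^1\big)\,d\pi_i\ \ge\ |D_if|\,\nu ,
\]
and $\mu\res G$ is absolutely continuous with respect to the measure in the middle. Hence $D_if\in\mathcal C_i$ for all $i$, and $A$ is invertible, $\mu$-almost everywhere on $G$. It remains to split $G$ according to the size of $\|A^{-1}\|$.
\end{proof}

\subsection{Regularization of the Jacobian matrix}

Fix a frame on $Y$ and write $D=(D_1,\dots,D_k)$. Properties 2 and 3 give
\begin{equation}\label{e:parts}
\int v\,D_iu\,d\nu=\int(b_iv-D_iv)\,u\,d\nu .
\end{equation}
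As $\LIP_b(Y)$ is dense in $L^2(\nu)$, this shows that $D$ is well defined on equivalence classes and closable in $L^2(\nu)$. Let $\cW$ be the domain of the closure. By approximation, \eqref{e:parts} holds on $\cW$. So do the chain rule for smooth functions with bounded gradient, and the Leibniz rule for the product of an element of $\cW$ with an element of $\LIP_b(Y)$.

It follows that $\int Du\cdot Dv\,d\nu$ is a Dirichlet form with domain $\cW$, and that it vanishes on constants. Let $L\ge0$ be the associated self-adjoint operator. Acting on each entry of $A$, put
\[
A_t=e^{-tL}A,\qquad\Xi_t=D\int_0^tA_{t'}\,dt',\qquad\beta_t=1+|DA_t|+\frac{|\Xi_t|}t .
\]

\begin{lemma}[square function]\label{l:square}
For $t>0$ and $v\in\cW$ we have, entry by entry,
\begin{equation}\label{e:weak}
\int v\,\partial_tA_t\,d\nu=-\int Dv\cdot DA_t\,d\nu,\qquad\int v\,(A-A_t)\,d\nu=\int Dv\cdot\Xi_t\,d\nu .
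\end{equation}
As $t\to0$, $A_t\to A$ in $L^2(\nu)$, and almost everywhere along rational $t$. Finally,
\[
e(\delta):=\int_0^{\delta^2}\!\!\int\beta_t^2\,d\nu\,dt\longrightarrow0\qquad\text{as }\delta\to0 .
\]
\end{lemma}

\begin{proof}
The identities say that $\partial_tA_t=-LA_t$ and $A-A_t=L\int_0^tA_{t'}\,dt'$. Convergence almost everywhere holds for every symmetric Markov semigroup and every function in $L^2$, by Stein's maximal theorem \cite[Chapter III]{Ste}. Let $\omega$ be the sum of the spectral measures of the entries of $A$, a finite measure on $[0,\infty)$. Then
\[
\int\Big(|DA_t|^2+\frac{|\Xi_t|^2}{t^2}\Big)\,d\nu=\int_{(0,\infty)}\Big(\xi e^{-2t\xi}+\frac{(1-e^{-t\xi})^2}{\xi t^2}\Big)\,d\omega(\xi).
\]
The integral of the last integrand over $t\in(0,\infty)$ is finite and independent of $\xi$. So $\beta_t^2$ is integrable on $(0,1)\times Y$.
\end{proof}

\section{Heat flow on the space of levels}\label{s:flow}

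In this section we fix a frame on $Y$, a bounded Lipschitz map $f:Y\to\R^k$ with matrix $A=(D_if_l)$, and $\Lambda\ge1$.

Choose a smooth function $\chi_0$ on $k\times k$ matrices, with values in $[0,1]$ and compact support in $\{T:\|T^{-1}\|<2\Lambda\}$, such that $\chi_0(A)=1$ wherever $\|A^{-1}\|\le\Lambda$. This is possible because $A$ is bounded. Put $\chi=\chi_0^2$ and
\begin{equation}\label{e:lambda}
\lambda=\chi(A)\,\nu,\qquad\lambda_y^\rho=\chi(A_{\rho^2})\,g_\rho(f-y)\,\nu .
\end{equation}
We also fix $\eta\in(0,\frac14]$. The constants $c,C,C_1,M_0$ depend only on $k$ and $\Lambda$. Constants denoted by $C'$ may depend on the frame, $f$, $\chi$ and $\eta$ as well. No constant depends on the sets and cutoff functions introduced below, or on their number.

\subsection{An almost monotone quantity}

Let $E_j\subset\R^k$ be finitely many Borel sets. For $t$ in an open subinterval of $(0,\infty)$, let each $\psi_j(t,x)$ be a smooth function of $t$ and of a bounded Lipschitz function of $x$. Suppose that
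\[
H(t,x,y)=\sum_j\psi_j(t,x)\,\mathbf 1_{E_j}(y)
\]
takes its values in $[0,1]$. The operators $P_t$, $\nabla$, $\Delta$, $\partial_l$ act in $y$, and $DH=\sum_jD\psi_j\,\mathbf 1_{E_j}$. For a sign $\kappa=\pm1$ we define
\[
F(u)=u-\kappa\eta u^2,\qquad U=P_tH,\qquad W=P_t\big[F(U)\big],\qquad I(t)=\int\chi(A_t)\,W\,d\nu .
\]
Here and below, \emph{a function of $(t,x,y)$ that is integrated against $\nu$ is evaluated at $y=f(x)$}. Note that $\frac12\le F'\le\frac32$ on $[0,1]$.

\begin{lemma}[differential inequality]\label{l:diff}
If $\kappa\,\partial_tH\ge0$, then
\[
\kappa I'(t)\ge\int\chi(A_t)\Big(P_{2t}\big[\tfrac12|\partial_tH|-|DH|^2\big]-C_1|\nabla p_t|*P_t|DH|\Big)\,d\nu-C'\int\beta_t^2\,d\nu .
\]
\end{lemma}

\begin{proof}
\textbf{Derivatives of $W$.} Put
\[
\Gamma=P_t|\nabla U|^2,\qquad\Gamma_1=P_{2t}|DH|^2,\qquad W_i=P_t\big[F'(U)\,P_tD_iH\big].
\]
Since $F'(U)\Delta U=\Delta F(U)+2\kappa\eta|\nabla U|^2$, we have
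\begin{equation}\label{e:dtW}
\partial_tW=2\Delta W+2\kappa\eta\,\Gamma+P_t\big[F'(U)\,P_t\partial_tH\big].
\end{equation}
For a bounded function $h$, the Cauchy--Schwarz inequality gives $|P_th|+t|\nabla^2P_th|\le C(P_th^2)^{1/2}$. We apply this to $F(U)$, to $F'(U)\nabla U$ and to $F'(U)P_tD_iH$, and obtain
\begin{equation}\label{e:bounds}
|W|+t|\nabla^2W|\le C,\qquad|\nabla W|+t|\nabla^3W|\le C\sqrt\Gamma,\qquad|W_i|+t|\nabla^2W_i|\le C\sqrt{\Gamma_1}.
\end{equation}
Directly from the definition,
\begin{equation}\label{e:mixed}
|\nabla W_i|\le\tfrac32\,|\nabla p_t|*P_t|DH| .
\end{equation}
The function $W$ is a quadratic polynomial in the $\psi_j$, with coefficients that are smooth in $(t,y)$. So for every multi-index $\alpha$ the chain rule yields
\begin{equation}\label{e:chain}
D_i\big[\partial^\alpha W(t,\cdot,f(\cdot))\big]=\partial^\alpha W_i+\sum_lA_{il}\,\partial_l\partial^\alpha W .
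\end{equation}

Call a quantity \emph{admissible} if its absolute value is at most
\[
C'\int\Big(\beta_t^2+\beta_t\,\chi_0(A_t)\big(\sqrt\Gamma+\sqrt{\Gamma_1}\big)\Big)\,d\nu .
\]

\textbf{Derivative of the weight.} The first identity of \eqref{e:weak} gives
\[
\int W\,\partial_t\big(\chi(A_t)\big)\,d\nu=-\sum_{a,b}\int D\big[W\,\partial_{ab}\chi(A_t)\big]\cdot D(A_t)_{ab}\,d\nu ,
\]
where $\partial_{ab}$ is the derivative with respect to a matrix entry. Since $|\partial_{ab}\chi|\le C'\chi_0$, this is admissible by \eqref{e:bounds} and \eqref{e:chain}.

\textbf{The Laplacian term.} Put $Z=\chi(A_t)A_t^{-1}$. This is a smooth compactly supported function of $A_t$, and
\[
|Z|\le C\chi(A_t),\qquad|DZ|\le C'\beta_t\,\chi_0(A_t).
\]
We have $\chi(A_t)\Delta W=\sum_{a,i,l}Z_{ai}(A_t)_{il}\,\partial_l\partial_aW$. Writing $A_t=A-(A-A_t)$ and using \eqref{e:chain}, we find
\begin{multline*}
\int\chi(A_t)\Delta W\,d\nu=\sum_{a,i}\int Z_{ai}\,D_i\big[\partial_aW(t,\cdot,f(\cdot))\big]\,d\nu
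-\sum_{a,i}\int Z_{ai}\,\partial_aW_i\,d\nu\\
-\sum_{a,i,l}\int(A-A_t)_{il}\,Z_{ai}\,\partial_l\partial_aW\,d\nu .
\end{multline*}
By \eqref{e:parts}, the first sum equals $\sum\int(b_iZ_{ai}-D_iZ_{ai})\,\partial_aW\,d\nu$, which is admissible. By \eqref{e:mixed}, the second is at most $C\int\chi(A_t)\,|\nabla p_t|*P_t|DH|\,d\nu$ in absolute value. To the third we apply the second identity of \eqref{e:weak}, together with $|\Xi_t|\le t\beta_t$ and \eqref{e:chain}. Its absolute value is at most
\[
C'\int t\beta_t\Big(\beta_t|\nabla^2W|+\chi(A_t)\Big(|\nabla^3W|+\sum_i|\nabla^2W_i|\Big)\Big)\,d\nu ,
\]
so it is admissible by \eqref{e:bounds}.

\textbf{Conclusion.} By Young's inequality, the sum of the admissible terms is at most
\[
\int\chi(A_t)\,(2\eta\Gamma+\Gamma_1)\,d\nu+C'\int\beta_t^2\,d\nu
\]
in absolute value. After multiplication by $\kappa$, the last two terms of \eqref{e:dtW} add up to at least $2\eta\Gamma+\frac12P_{2t}|\partial_tH|$. The terms in $\Gamma$ cancel, and the lemma follows.
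\end{proof}

\subsection{Comparison at all scales}

\begin{proposition}\label{p:key}
The measure $f_\#\lambda$ is absolutely continuous. Write $\lambda=\int_{\R^k}\lambda_y\,dy$ for the resulting disintegration, with $\lambda_y$ concentrated on $f^{-1}(y)$.

Let $M\ge M_0$ and $0<\delta\le1$. Consider finitely many nonempty closed sets $S_j\subset Y$, Borel sets $E_j\subset\R^k$ of finite measure, and numbers $0<\rho_j\le\delta$. Put $S_j^+=B(S_j,M\rho_j)$, and suppose that the sets $S_j^+\times E_j$ are pairwise disjoint. Then
\begin{align}
(1-\eta)\sum_j\int_{E_j}\lambda_y(S_j)\,dy&\le\sum_j\int_{E_j}\lambda_y^{\rho_j}(S_j^+)\,dy+\mathcal R,\label{e:key1}\\
\sum_j\int_{E_j}\lambda^{\rho_j}_y(S_j)\,dy&\le(1+\eta)\sum_j\int_{E_j}\lambda_y(S_j^+)\,dy+\mathcal R,\label{e:key2}
\end{align}
where
\[
\mathcal R=e^{-cM^2}\sum_j\rho_j^{-k}\,\nu(S_j^+)\,|E_j|+C'e(\delta).
\]
\end{proposition}

\begin{proof}
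\textbf{Choice of the cutoff functions.} Let $\vartheta$ be smooth and nonincreasing, with $\vartheta=1$ on $(-\infty,0]$, $\vartheta=0$ on $[\frac12,\infty)$ and $|\vartheta'|\le3$. Put
\[
d_j(x)=\min\Big\{1,\frac{\dist(x,S_j)}{M\rho_j}\Big\},\qquad a_j(t)=\frac12\Big(\frac t{\rho_j^2}\Big)^{1/4}.
\]
For $0\le t\le\rho_j^2$ we take
\[
\psi_j=\vartheta(d_j-a_j)\quad\text{if }\kappa=1,\qquad\qquad\psi_j=\vartheta(d_j-\tfrac12+a_j)\quad\text{if }\kappa=-1 .
\]
In both cases $\mathbf 1_{S_j}\le\psi_j\le\mathbf 1_{S_j^+}$. For $t>\rho_j^2$ we take $\psi_j=0$, and omit the index $j$ from the sums. Disjointness gives $0\le H\le1$, so Lemma \ref{l:diff} applies between the times $\rho_j^2$.

Let $q_j$ denote $|\vartheta'|$ evaluated at the same argument as $\vartheta$. Then $q_j\le3\cdot\mathbf 1_{S_j^+}$, and for $t<\rho_j^2$
\[
\kappa\,\partial_t\psi_j=a_j'q_j,\qquad|D\psi_j|\le\frac{\sqrt k\,q_j}{M\rho_j},\qquad a_j'=\tfrac18\rho_j^{-1/2}t^{-3/4}\ge\frac1{8\rho_j^2}.
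\]

\textbf{Estimate of the derivative.} Let $M_0^2\ge96k$. By disjointness, $|DH|^2=\sum_j|D\psi_j|^2\mathbf 1_{E_j}\le\frac14|\partial_tH|$. The expression in large parentheses in Lemma \ref{l:diff} is therefore at least
\[
\sum_jq_j\;h_j*P_t\mathbf 1_{E_j},\qquad\text{where}\quad h_j=\frac{a_j'}4\,p_t-\frac{C_1\sqrt k}{M\rho_j}\,|\nabla p_t| .
\]
Since $|\nabla p_t(y)|=\frac{|y|}{2t}p_t(y)$, the kernel $h_j$ is negative only where $|y|^2/t\ge cM^2\rho_j/\sqrt t$. As $|\nabla p_t(y)|\le Ct^{-(k+1)/2}e^{-|y|^2/8t}$, it follows that everywhere
\[
h_j\ge-C\rho_j^{-1}t^{-(k+1)/2}\exp\big(-cM^2\rho_j/\sqrt t\big).
\]
With the substitution $t=\rho_j^2/v^2$, the integral of the right side over $0<t<\rho_j^2$ becomes
\[
-2C\rho_j^{-k}\int_1^\infty v^{k-2}e^{-cM^2v}\,dv .
\]
This is at least $-\rho_j^{-k}e^{-cM^2}$, after decreasing $c$ and increasing $M_0$. The function $P_t\mathbf 1_{E_j}$ has integral $|E_j|$. Hence, the derivative being taken between the times $\rho_j^2$,
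\begin{equation}\label{e:integrated}
\int_{t_0}^{\delta^2}\kappa I'(t)\,dt\ge-\mathcal R\qquad\text{for }0<t_0<\min_j\rho_j^2,
\end{equation}
where the factor $3$ in the bound on $q_j$ has been absorbed by one more change of $c$.

\textbf{Estimate of the jumps.} At time $t=\rho_j^2$ we remove the term of index $j$, one term at a time if several of these times coincide. The function $U$ then decreases by $\psi_jP_t\mathbf 1_{E_j}$, and $I$ decreases by an amount that we call $\Delta_j$. At this time
\[\int_S\chi(A_t)\,P_{2t}\mathbf 1_{E_j}\,d\nu=\int_{E_j}\lambda_y^{\rho_j}(S)\,dy
\]
for every Borel set $S$. We have $F'\le1$ if $\kappa=1$, and $F'\ge1$ if $\kappa=-1$. Consequently
\begin{equation}\label{e:jumps}
\Delta_j\le\int_{E_j}\lambda_y^{\rho_j}(S_j^+)\,dy\quad\text{if }\kappa=1,\qquad\quad
\Delta_j\ge\int_{E_j}\lambda_y^{\rho_j}(S_j)\,dy\quad\text{if }\kappa=-1 .
\end{equation}
Since $I(t)=0$ for $t>\delta^2$, inequality \eqref{e:integrated} reads
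\begin{equation}\label{e:total}
\kappa\Big(I(t_0)-\sum_j\Delta_j\Big)\le\mathcal R .
\end{equation}

\textbf{The limit $t_0\to0$.} The function $W$ is nonnegative and bounded, and $\chi(A_t)\to\chi(A)$ in $L^1(\nu)$. Put $u(x)=H(0,x,f(x))$. If $f(x)$ is a Lebesgue point of all the $\mathbf 1_{E_j}$, then
\begin{equation}\label{e:initial}
\big|W(t,x,f(x))-F(u(x))\big|\le\tfrac32\,P_{2t}\big|H(t,x,\cdot)-u(x)\big|\,(f(x))\longrightarrow0 .
\end{equation}

Take first $\kappa=1$ and a single term, with $S_1=Y$, $\rho_1=\delta$ and $E_1=E$ open. Then \eqref{e:initial} holds on $f^{-1}(E)$, and \eqref{e:jumps} and \eqref{e:total} give
\[
(1-\eta)\,\lambda(f^{-1}(E))\le2\delta^{-k}\nu(Y)\,|E|+C'e(\delta).
\]
Let $E$ shrink around a given null set, and then let $\delta\to0$. This proves that $f_\#\lambda$ is absolutely continuous.

Returning to the general case, we now know that \eqref{e:initial} holds $\lambda$-almost everywhere. So $I(t_0)\to\int F(u)\,d\lambda$. We have $F(u)\ge(1-\eta)u$ if $\kappa=1$, $F(u)\le(1+\eta)u$ if $\kappa=-1$, and
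\[
\sum_j\int_{E_j}\lambda_y(S_j)\,dy\le\int u\,d\lambda\le\sum_j\int_{E_j}\lambda_y(S_j^+)\,dy .
\]
Thus \eqref{e:jumps} and \eqref{e:total} give \eqref{e:key1} for $\kappa=1$ and \eqref{e:key2} for $\kappa=-1$.
\end{proof}

\section{Metric properties of level sets}\label{s:metric}

In this section $\mu$ is any Borel measure on $X$ that is finite on bounded sets. A \emph{$K$-gauge at $x$} is a nondecreasing function $m:(0,\infty)\to(0,\infty)$ such that
\[
\mu(B(x,r))\le m(r)\qquad\text{and}\qquad m(2r)\le Km(r)\qquad\text{for all }r>0 .
\]
In setting (D) we shall take $m(r)=\mu(B(x,r))$, and in setting (H) a multiple of $r^s$.

\begin{theorem}[level sets are close to thick level sets]\label{t:fibres}
Let $f$ be a submersion on a Borel set $R$ with $\mu(R)<\infty$. Then
\[
\mu\res R=\int_{\R^k}\mu_y\,dy,
\]
where $\mu_y$ is a finite measure concentrated on $R\cap f^{-1}(y)$.

Let $f$ be a $\Lambda$-submersion on $G\subset R$. For almost every $y$, for $\mu_y$-almost every $x\in G$, and for every $K$-gauge $m$ at $x$, the following holds.
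\begin{enumerate}
\item $\displaystyle\limsup_{r\to0}\frac{r^k\mu_y(B(x,r))}{m(r)}\le C(k,\Lambda,K)$.
\item Let $0<\eps\le\eps_0(k,\Lambda,K)$. If $r$ is small enough, then for all $\rho\in[\eps^3r,\eps^2r]$ and all Borel sets $S\subset B(x,r)$,
\[
\mu_y(S)\le\mu_y^\rho\big(B(S,\eps r)\big)+e^{-1/\eps}\frac{m(r)}{r^k},\qquad
\mu^\rho_y(S)\le\mu_y\big(B(S,\eps r)\big)+e^{-1/\eps}\frac{m(r)}{r^k}.
\]
\item If $m(r)=\mu(B(x,r))$ and $\Lip f(x)\le a$, then
$\displaystyle\liminf_{r\to0}\frac{r^k\mu_y(B(x,r))}{m(r)}\ge c(k,\Lambda,K,a)>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume $\Lambda\ge1$. Take the frame attached to $G$, regard $\mu$ as a measure on $Y$, and use the notation of Section \ref{s:flow}. Since $\chi(A)=1$ on $G$ up to a $\mu$-null set, we have $\mu\res G\ll\lambda$. By Proposition \ref{p:key}, $f_\#(\mu\res G)$ is absolutely continuous. Countably many such sets $G$ cover almost all of $R$, so the disintegration exists.

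\textbf{Countably many tests.} Fix a countable dense set $Y_0\subset Y$. Call a ball \emph{basic} if its centre is in $Y_0$ and its radius is rational. Fix $\eta\in(0,\frac14]$ and an integer $M\ge M_0$. A \emph{test} consists of a basic ball $B(z,r)$, a nonempty finite union $S\subset B(z,r)$ of basic balls, and a rational number $0<\rho\le r/M$. A level $y$ \emph{passes} the test if
\begin{equation}\label{e:test}
\lambda_y(S)\le\lambda_y^\rho\big(B(S,M\rho)\big)+\mathcal Q\qquad\text{and}\qquad\lambda^\rho_y(S)\le\lambda_y\big(B(S,M\rho)\big)+\mathcal Q,
\end{equation}
where
\[
\mathcal Q=2\eta\,\lambda_y(B(z,5r))+e^{-cM^2}\rho^{-k}\nu(B(z,2r))
\]
and $c$ is the constant of Proposition \ref{p:key}. We claim that for $\lambda$-almost every $x$ there is $\delta>0$ such that $f(x)$ passes all tests with $x\in B(z,r)$ and $r<\delta$.

Fix one of the two inequalities in \eqref{e:test}, and a finite list of tests with $1\ge\delta>r_1\ge r_2\ge\cdots$. Let $E_j^0$ be the set of levels, in a fixed ball containing $f(Y)$, for which this inequality fails in the $j$th test. Define inductively
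\[
E_j=E_j^0\setminus\bigcup\big\{E_i:\ i<j,\ B(z_i,2r_i)\cap B(z_j,2r_j)\ne\varnothing\big\}.
\]
The sets $B(z_j,2r_j)\times E_j$ are pairwise disjoint, so Proposition \ref{p:key} applies to the $S_j$, $E_j$ and $\rho_j$. Put
\[
\mathcal T=\sum_j\int_{E_j}\lambda_y(B(z_j,5r_j))\,dy<\infty .
\]
Integrate the failed inequality over $E_j$, sum over $j$, and compare with \eqref{e:key1} or \eqref{e:key2}. The result is $2\eta\mathcal T\le\eta\mathcal T+C'e(\delta)$.

On the other hand, if $x\in B(z_j,r_j)$ and $f(x)\in E_j^0$, then for some $i\le j$ we have $f(x)\in E_i$ and $x\in B(z_i,5r_i)$. The set of all such points $x$ therefore has $\lambda$-measure at most $\mathcal T\le C'e(\delta)/\eta$. This bound does not depend on the list, so it holds for the countable family of all tests with $r<\delta$. It tends to $0$ with $\delta$, which proves the claim.

\textbf{Arbitrary sets.} Fix a point $x$ for which the claim holds for all rational $\eta$ and all $M$, and put $y=f(x)$. Let $\eps\le\frac12$ be so small that $M=\lfloor1/(2\eps)\rfloor\ge M_0$, and set $\omega(\eps)=\eps^{-3k}e^{-cM^2}$.

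A nonempty compact set $S\subset B(x,r)$ is contained in a finite union $S'\subset B(S,\eps r/2)$ of basic balls. Choose $z\in Y_0$ with $d(z,x)\le r/4$ and a rational $r'\in[\frac32r,\frac74r]$. Then $S'\cup\{x\}\subset B(z,r')$ and $B(z,5r')\subset B(x,9r)$. For $\rho\le\eps^2r$ we also have $B(S',M\rho)\subset B(S,\eps r)$. As $\eta$ is arbitrary, the claim shows that both differences
\[
\lambda_y(S)-\lambda_y^\rho\big(B(S,\eps r)\big)\qquad\text{and}\qquad\lambda^\rho_y(S)-\lambda_y\big(B(S,\eps r)\big)
\]
are at most
\begin{equation}\label{e:forlambda}
o\big(\lambda_y(B(x,9r))\big)+\omega(\eps)\,r^{-k}\nu(B(x,9r)).
\end{equation}
Here $\eps$ is fixed and $r\to0$, and the estimate is uniform in $S$ and in the rational number $\rho\in[\eps^3r,\eps^2r]$. By inner regularity it holds for all Borel sets $S\subset B(x,r)$.

\textbf{Passage from $\lambda$ to $\mu$.} Let $w$ be the density with respect to $\mu$ of the absolutely continuous part of $\nu$. It is positive and finite $\mu$-almost everywhere on $G$. By Lemma \ref{l:lebesgue}, for $\mu$-almost every $x\in G$,
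\[
|\nu-w(x)\mu|(B(x,9r))=o\big(\mu(B(x,45r))\big).
\]
By Lemma \ref{l:square} and Egorov's theorem, almost all of $G$ is covered by countably many Borel sets $G'$ on which $\chi(A_t)\to1$ uniformly along rational $t$. At almost every $x\in G'$, Lemma \ref{l:lebesgue} gives $\mu(B(x,9r)\setminus G')=o(\mu(B(x,45r)))$. Now
\[
|\chi(A_{\rho^2})\nu-w(x)\mu|\le|\nu-w(x)\mu|+w(x)\big(1-\chi(A_{\rho^2})\big)\mu
\]
and $g_\rho\le(\eps^3r)^{-k}$. Hence, uniformly for our values of $\rho$,
\[
|\lambda_y^\rho-w(x)\mu_y^\rho|(B(x,9r))=o\big(r^{-k}\mu(B(x,45r))\big).
\]
Next, the Lebesgue decomposition of $\lambda$ with respect to $\mu\res R$ is $\chi(A)w\,\mu\res R+\lambda\res N$, for some Borel set $N$ with $\mu(R\cap N)=0$. By uniqueness of disintegrations, for almost every $y$ we have $\lambda_y=\chi(A)w\,\mu_y+\lambda_y\res N$ and $\mu_y(N)=0$. Lemma \ref{l:lebesgue}, applied on the level set, then gives for $\mu_y$-almost every $x\in G$
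\[
|\lambda_y-w(x)\mu_y|(B(x,9r))=o\big(\mu_y(B(x,45r))\big).
\]
Insert these three estimates in \eqref{e:forlambda} and divide by $w(x)$. For almost every $y$, $\mu_y$-almost every $x\in G$ and small $r$, both differences
\[
\mu_y(S)-\mu_y^\rho\big(B(S,\eps r)\big)\qquad\text{and}\qquad\mu^\rho_y(S)-\mu_y\big(B(S,\eps r)\big)
\]
are at most
\begin{equation}\label{e:formu}
o\big(\mu_y(B(x,45r))\big)+2\omega(\eps)\,r^{-k}\mu(B(x,45r)).
\end{equation}
By continuity in $\rho$, this holds for all real $\rho\in[\eps^3r,\eps^2r]$.

\textbf{Conclusion.} We have $\mu(B(x,45r))\le K^6m(r)$. Choose $\eps_0$ so that the preceding steps apply and $2K^6\omega(\eps)\le\frac12e^{-1/\eps}$ for all $\eps\le\eps_0$. Put $\theta(r)=r^k\mu_y(B(x,r))/m(r)$. Taking $S=B(x,r)$, $\eps=\eps_0$ and $\rho=\eps_0^2r$ in \eqref{e:formu}, we obtain
\[
\theta(r)\le K\eps_0^{-2k}+1+o(1)\,\theta(45r).
\]
The function $\theta$ is bounded on compact subintervals of $(0,\infty)$. By iteration it is bounded near $0$, and then $\limsup_{r\to0}\theta(r)\le K\eps_0^{-2k}+1$. This is assertion 1. It shows that the first term of \eqref{e:formu} is $o(m(r)/r^k)$, which gives assertion 2.

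For assertion 3, take $\rho=\eps^2r$ and $S=B(x,\rho)$, so that $B(S,\eps r)\subset B(x,r)$. For small $r$ we have $g_\rho(f-y)\ge c(k,a)\,r^{-k}$ on $S$. Also $\mu(S)\ge K^{-1}\eps^{2\log_2K}m(r)$. The second inequality of assertion 2 gives
\[
\liminf_{r\to0}\theta(r)\ge c(k,a)\,K^{-1}\eps^{2\log_2K}-e^{-1/\eps},
\]
which is positive for a suitable $\eps=\eps(k,\Lambda,K,a)$.
\end{proof}

\section{Coarea formula}\label{s:coarea}

\subsection{The coarea factor}

\begin{proposition}\label{p:coarea}
In setting (D) or (H), let $f$ be a submersion on a Borel set $R\subset X'$ of finite measure, and let $\cf_f$ be the function of Lemma \ref{l:upper}.
\begin{enumerate}
\item We have $\cf_f>0$ almost everywhere on $R$. In (D), if $f$ is a $\Lambda$-submersion on $G\subset R$, then $\cf_f\ge c(k,\Lambda,K)>0$ almost everywhere on $G$.
\item For almost every $y$ we have $\sigma\res\big(R\cap f^{-1}(y)\big)=\cf_f\,\mu_y$.
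\item If the sizes are stable, then $\Theta_f$ exists and equals $1/\cf_f$ almost everywhere on $R$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use Theorem \ref{t:fibres} with $m(r)=\mu(B(x,r))$ in (D), and with $m(r)=C_x(2r)^s$ in (H), where $C_x$ comes from Remark \ref{r:theta}. A cell $(S,r)$ that contains $x$ satisfies
\begin{equation}\label{e:cell}
S\subset B(x,2r)\qquad\text{and}\qquad m(2r)/r^k\le C\,\zeta(S,r),
\end{equation}
with $C=K^2$ in (D), and with $C$ depending on $x$ in (H).

By assertion 1 of the theorem, $\Theta(\mu_y,x)<\infty$ for almost every $y$ and $\mu_y$-almost every $x$. By Lemma \ref{l:federer}(1), $\mu_y\ll\sigma\res f^{-1}(y)$. If $E\subset R$ is Borel and $\int_E\cf_f\,d\mu=0$, it follows that $\mu_y(E)=0$ for almost every $y$, and so $\mu(E)=0$. In (D) we have $\Theta(\mu_y,x)<C(k,\Lambda,K)$ on $G$, and the same lemma gives $\mu(E)\le C\int_E\cf_f\,d\mu$ for $E\subset G$. This proves 1.

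By Lemma \ref{l:upper}, both sides of the equality in 2 are disintegrations of $\cf_f\,\mu\res R$ along $f$ with respect to Lebesgue measure. So they agree for almost every $y$.

We prove 3. Put $\Sigma=R\cap f^{-1}(y)$. By 2, Lemma \ref{l:lebesgue} and assertion 1 of the theorem, at $\mu_y$-almost every $x$
\begin{equation}\label{e:density}
\big|\sigma\res\Sigma-\cf_f(x)\mu_y\big|(B(x,r))=o\big(\mu_y(B(x,5r))\big)=o\big(m(r)/r^k\big).
\end{equation}
Lemma \ref{l:federer}(2) and \eqref{e:cell} now give $\Theta(\mu_y,x)=1/\cf_f(x)$.

For small $\tau$ put $\eps=\tau^{2/5}$. Let $(S,r)$ be a cell containing $x$, and let $(S',r')$ be its $2\eps$-enlargement. Both $\tau r$ and $\tau r'$ belong to $[2\eps^3r,2\eps^2r]$. Assertion 2 of the theorem at radius $2r$ gives, for small $r$,
\[
\mu_y(S)\le\mu_y^{\tau r'}(S')+Ce^{-1/\eps}\zeta(S,r),\qquad\mu_y^{\tau r}(S)\le\mu_y(S')+Ce^{-1/\eps}\zeta(S,r).
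\]
By stability, $\zeta(S',r')\le(1+\gamma_\eps)\zeta(S,r)$ with $\gamma_\eps\to0$ as $\eps\to0$. Dividing by $\zeta(S,r)$ and passing to the upper limit, we get
\[
\Theta(\mu_y,x)\le(1+\gamma_\eps)\Theta_f^\tau(x)+Ce^{-1/\eps},\qquad\Theta_f^\tau(x)\le(1+\gamma_\eps)\Theta(\mu_y,x)+Ce^{-1/\eps}.
\]
Hence $\Theta_f^\tau(x)\to1/\cf_f(x)$ for almost every $y$ and $\mu_y$-almost every $x$. The subset of $R$ where this fails is measurable by Remark \ref{r:theta}, so it is $\mu$-null.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:general}]
Apply Lemma \ref{l:upper}, Lemma \ref{l:alberti} and Proposition \ref{p:coarea} in setting (H), with $X'=R$ and $\mu=\Ha^s\res R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Formula \eqref{e:coarea} and the upper bound on $\cf_f$ are Lemma \ref{l:upper}. Let $G$ and $T$ be as in Lemma \ref{l:PI}. Proposition \ref{p:coarea}, applied to $Tf$, gives almost everywhere on $G$
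\[
|\det T|\,\cf_f=\cf_{Tf}\ge c(k,2,K)\ge c(k,2,K)\,(2\sqrt k)^{-k}\,|\det T|\Jac f .
\]
After modifying $\cf_f$ on a null set, this is property 1.

In a length space the sizes are stable, so $\cf_f=1/\Theta_f$ almost everywhere on $\{\Jac f>0\}$. At a point $x$ of differentiability in a chart $\phi$, Remark \ref{r:theta} gives $\Theta_f(x)=\Theta_{df(x)\circ\phi}(x)$. Where $df(x)$ has rank less than $k$, we have $\cf_f(x)=0$. This is property 2.

If $\mu$ is Ahlfors $s$-regular, it is comparable to $\Ha^s$, and $\Sp^{-k}$ is comparable to $\Ha^{s-k}$. The bounds on $\cf_f$ thus carry over to setting (H), where the sizes are always stable. This is property 3.

For almost every $y$, property 1 shows that $\Sp^{-k}\res f^{-1}(y)$ is finite on bounded sets and concentrated on the union of the sets $G$. The upper bound in property 4 follows from Lemma \ref{l:federer}(2). The maps $f$ and $Tf$ have the same level sets. For the lower bound on $G$ we may therefore assume that $T=\mathrm{Id}$, and take $R=G$. It then follows from \eqref{e:density}, the bound $\cf_f\ge c(k,2,K)$, and assertion 3 of Theorem \ref{t:fibres} with $a=2\sqrt k$.
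\end{proof}

\subsection{Application to sub-Riemannian geometry}

Let $\mathbb W$ be a graded nilpotent group of homogeneous dimension $s\ge k$, with a left invariant homogeneous distance and a Haar measure $\mu_0$. Let $f_0:\mathbb W\to\R^k$ be a homogeneous morphism. By left invariance, the function $\cf_{f_0}$ of setting (H) is a constant, which we denote by $\cf(f_0)$. This is Magnani's coarea factor \cite{Mag1}, up to normalization. It vanishes if $f_0$ is not surjective, because then $\Jac f_0=0$.

\begin{corollary}\label{c:SR}
Let $(X,d,\mu)$ be one of the following spaces:
\begin{enumerate}
\item a Carnot group with a Haar measure, or a compact connected equiregular sub-Riemannian manifold with a smooth volume;
\item a $C^1_H$ submanifold of codimension $\ell<n$ in $\He^n$, with the Kor\'anyi distance and the spherical Hausdorff measure of dimension $2n+2-\ell$.
\end{enumerate}
Let $s$ be its Hausdorff dimension and $k\le s$. For every Lipschitz map $f:X\to\R^k$ and every Borel set $E\subset X$,
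\[
\int_{\R^k}\Ha^{s-k}\big(E\cap f^{-1}(y)\big)\,dy=\int_E\cf\big(D_hf(x)\big)\,d\mu(x),
\]
where $D_hf(x)$ is the Pansu differential, defined on the tangent group at $x$.
\end{corollary}

\begin{proof}
The statement is local. In case 2 we work in the interior of a compact piece of $X$, so that we are in setting (H).

We use the following known fact. At almost every $x$, the spaces $(X,d/r,r^{-s}\mu,x)$ converge as $r\to0$, in the pointed measured Gromov--Hausdorff sense, to a group $(\mathbb W,\mu_0)$ as above, and the maps $(f-f(x))/r$ converge locally uniformly to a homogeneous morphism $f_0=D_hf(x)$. See \cite{Pan,Bel,MM} in case 1, and \cite{JNV1,JNV2} in case 2. At such a point $\Jac f(x)=\Jac f_0$. If $f_0$ is not surjective, then $\cf_f(x)=0=\cf(f_0)$ by Lemma \ref{l:upper}. Let $R$ be the set of the remaining points.

\textbf{The map $f$ is a submersion on $R$.} In case 1, $X$ is a PI space (see \cite{HK}), and Lemma \ref{l:PI} applies.

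In case 2, let $\mathbf n$ be the unit horizontal $\ell$-covector normal to $X$. Let $\xi$ be the exterior product of $\ell+1$ commuting left invariant horizontal vector fields. Define a continuous horizontal field $V_\xi$ tangent to $X$ by $\langle\alpha,V_\xi\rangle=\langle\alpha\wedge\mathbf n,\xi\rangle$. The Rumin current of $X$ has locally no boundary \cite[Theorem 1.5 and Proposition 7.5]{Vit}. Since $\ell<n$, its boundary is defined by the ordinary exterior derivative. Testing with the Rumin form $u\,\iota_\xi\mathrm{vol}$, we get $\int V_\xi u\,d\mu=0$ for smooth $u$ with small support.

After a smooth cutoff, $V_\xi\mu$ is thus a compactly supported vector measure in $\R^{2n+1}$ whose divergence is a measure. By Smirnov's theorem \cite{Smi}, it is a superposition of Lipschitz curves without cancellation. These curves lie in $X$ and are positively tangent to $V_\xi$. In particular they are horizontal. After cutting and reparametrizing them, we obtain an Alberti representation of $\mu$ on the set where the field does not vanish. Along its curves, $(f\circ\gamma)'$ is a positive multiple of $D_hf(V_\xi)$ at almost every time spent in $R$.

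The vectors $V_\xi(x)$ span the horizontal tangent space $\ker\mathbf n(x)$. Indeed, let $\alpha$ be a horizontal covector that does not vanish on this space. The kernel of $\alpha\wedge\mathbf n(x)$ defines a vertical subgroup of codimension $\ell+1\le n$. It has a horizontal complement \cite{FSSC}, and the corresponding $\xi$ satisfies $\langle\alpha,V_\xi(x)\rangle\ne0$. Hence $R$ splits into countably many Borel sets, on each of which the vectors $D_hf(V_{\xi_i})$ lie in fixed independent cones for suitable $\xi_1,\dots,\xi_k$. So Lemma \ref{l:alberti} applies.

\textbf{Identification of the factor.} By Proposition \ref{p:coarea}, $\cf_f=1/\Theta_f$ almost everywhere on $R$. For $x\in R$ we claim that
\begin{equation}\label{e:tangent}
\Theta_f^\tau(x)=\sup\Big\{\int_Sg_\tau(f_0)\,d\mu_0:\ S\subset\mathbb W\text{ closed},\ 0\in S,\ \diam S\le1\Big\}.
\end{equation}
Rescaled cells containing $x$ converge, along a subsequence, to a set $S$ of this kind. Upper semicontinuity of weak limits of measures on compact sets gives the inequality $\le$. Conversely, given $S$ and $\gamma>0$, the points at rescaled distance at most $\gamma$ from $S$ form a cell of radius $(1+2\gamma)r$, which contains $x$ for small $r$. Lower semicontinuity on open sets gives the inequality $\ge$ as $\gamma\to0$.

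The right side of \eqref{e:tangent} is also the value of $\Theta^\tau_{f_0}$ at every point of $\mathbb W$. The morphism $f_0$ maps the first layer onto $\R^k$, so the left translates of $k$ suitable horizontal segments give locally $f_0$-independent Alberti representations of $\mu_0$. Proposition \ref{p:coarea}, applied to $f_0$, yields $\Theta_f(x)=\Theta_{f_0}=1/\cf(f_0)$.
\end{proof}

\begin{remark}
For $X=\He^1$ and $k=2$, the factor $\cf(D_hf)$ is a constant multiple of the absolute value of the horizontal Jacobian determinant. We recover the formula asked for in \cite{Koz} and proved in \cite{AY}. The argument above does not cover submanifolds of codimension $\ell=n$, where the Rumin differential has order two.
\end{remark}

\appendix
\section{Remarks on the differentiation of measures}

Both lemmas are standard. We recall the proofs because we use them without any doubling assumption on the measures involved. The modified maximal function in the first one is taken from \cite{NTV}.

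\begin{lemma}\label{l:lebesgue}
Let $\alpha$ and $\alpha'$ be Borel measures on a separable metric space, finite on bounded sets, and let $\alpha'=h\alpha+\alpha''$ be the Lebesgue decomposition. Then for $\alpha$-almost every $x$,
\[
|\alpha'-h(x)\alpha|(B(x,r))=o\big(\alpha(B(x,5r))\big)\qquad\text{as }r\to0 .
\]
\end{lemma}

\begin{proof}
We may assume that the measures are finite. For a finite measure $\gamma$, the $5r$-covering theorem shows that the set where
\[
\sup_{r<1}\frac{\gamma(B(x,r))}{\alpha(B(x,5r))}>t
\]
has outer $\alpha$-measure at most $1/t$ times the total mass of $\gamma$. The conclusion is obvious if $h$ is continuous and $\alpha''$ is concentrated on a closed $\alpha$-null set. In general, approximate $h$ in $L^1(\alpha)$ by continuous functions and $\alpha''$ by its restrictions to such sets, and apply the above estimate to the errors.
\end{proof}

\begin{lemma}[{\cite[2.10.17, 2.10.18]{Fed}}]\label{l:federer}
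In setting (D) or (H) the following holds.
\begin{enumerate}
\item If $\alpha$ is a finite Borel measure and $\Theta(\alpha,x)<t$ for all $x\in E$, then the outer measure of $E$ satisfies $\alpha^*(E)\le t\,\sigma(E)$.
\item If $\Sigma$ is a Borel set with $\sigma(\Sigma)<\infty$, then $\Theta(\sigma\res\Sigma,x)=1$ for $\sigma$-almost every $x\in\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E_\delta$ be the set of $x\in E$ such that $\alpha(S)\le t\zeta(S,r)$ for all cells containing $x$ with $r<\delta$. Summing over a cover gives $\alpha^*(E_\delta)\le t\sigma(E)$, and $E_\delta$ increases to $E$ as $\delta\to0$. This proves 1. Taking $\alpha=\sigma\res\Sigma$ and $t<1$, it also shows that the density in 2 is at least $1$ almost everywhere.

Now let $E=\{x\in\Sigma:\Theta(\alpha,x)>t\}$ with $t>1$, and let $O\supset E$ be open. Among the cells contained in $O$ with $r<\delta$ and $\alpha(S)>t\zeta(S,r)$, choose a disjoint family $(S_i,r_i)$ such that every other one meets some $S_i$ with $r_i\ge r/2$. Then $\sum\zeta(S_i,r_i)\le\alpha(O)/t$. For each $N$, the set $E$ is covered by $S_1,\dots,S_N$ and the $4$-enlargements of the remaining $S_i$. Enlargement multiplies the size by a bounded factor, so letting $N\to\infty$ gives $\sigma_{9\delta}(E)\le\alpha(O)/t$. Hence $\sigma(E)\le\sigma(E)/t$, and $\sigma(E)=0$.
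\end{proof}

\begin{thebibliography}{FSSC}
\addcontentsline{toc}{section}{References}
\small

\bibitem[AM]{AM} G. Alberti and A. Marchese, On the differentiability of Lipschitz functions with respect to measures in the Euclidean space, \emph{Geom. Funct. Anal.} 26 (2016).

\bibitem[Amb]{Amb} L. Ambrosio, Fine properties of sets of finite perimeter in doubling metric measure spaces, \emph{Set-Valued Anal.} 10 (2002).

\bibitem[AK]{AK} L. Ambrosio and B. Kirchheim, Rectifiable sets in metric and Banach spaces, \emph{Math. Ann.} 318 (2000).

\bibitem[AY]{AY} G. Antonelli and R. Young, Area of H\"older curves and coarea formula on the Heisenberg group, arXiv:2605.15987.

\bibitem[Bat]{Bat} D. Bate, Structure of measures in Lipschitz differentiability spaces, \emph{J. Amer. Math. Soc.} 28 (2015).

\bibitem[BW]{BW} D. Bate and J. Weigt, Alberti representations, rectifiability of metric spaces and higher integrability of measures satisfying a PDE, preprint (2025).

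\bibitem[Bel]{Bel} A. Bella\"iche, The tangent space in sub-Riemannian geometry, in \emph{Sub-Riemannian Geometry}, Progr. Math. 144, Birkh\"auser, 1996.

\bibitem[BCT]{BCT} J. Bennett, A. Carbery and T. Tao, On the multilinear restriction and Kakeya conjectures, \emph{Acta Math.} 196 (2006).

\bibitem[Buc]{Buc} S. M. Buckley, Is the maximal function of a Lipschitz function continuous?, \emph{Ann. Acad. Sci. Fenn. Math.} 24 (1999).

\bibitem[Che]{Che} J. Cheeger, Differentiability of Lipschitz functions on metric measure spaces, \emph{Geom. Funct. Anal.} 9 (1999).

\bibitem[Cor]{Cor} F. Corni, A reverse coarea-type inequality in Carnot groups, \emph{Ann. Inst. Fourier} 72 (2022).

\bibitem[DMR]{DMR} G. De Philippis, A. Marchese and F. Rindler, On a conjecture of Cheeger, in \emph{Measure Theory in Non-Smooth Spaces}, De Gruyter, 2017.

\bibitem[DR]{DR} G. De Philippis and F. Rindler, On the structure of $\mathcal A$-free measures and applications, \emph{Ann. of Math.} 184 (2016).

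\bibitem[DiM]{DiM} S. Di Marino, Sobolev and BV spaces on metric measure spaces via derivations and integration by parts, preprint (2014).

\bibitem[EH]{EH} B. Esmayli and P. Haj\l asz, The coarea inequality, \emph{Ann. Fenn. Math.} 46 (2021).

\bibitem[Fed]{Fed} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem[FHK]{FHK} B. Franchi, P. Haj\l asz and P. Koskela, Definitions of Sobolev classes on metric spaces, \emph{Ann. Inst. Fourier} 49 (1999).

\bibitem[FSSC]{FSSC} B. Franchi, R. Serapioni and F. Serra Cassano, Regular submanifolds, graphs and area formula in Heisenberg groups, \emph{Adv. Math.} 211 (2007).

\bibitem[HK]{HK} P. Haj\l asz and P. Koskela, Sobolev met Poincar\'e, \emph{Mem. Amer. Math. Soc.} 145 (2000).

\bibitem[JNV1]{JNV1} A. Julia, S. Nicolussi Golo and D. Vittone, Area of intrinsic graphs and coarea formula in Carnot groups, \emph{Math. Z.} 301 (2022); arXiv:2004.02520.

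\bibitem[JNV2]{JNV2} A. Julia, S. Nicolussi Golo and D. Vittone, Lipschitz functions on submanifolds of Heisenberg groups, \emph{Int. Math. Res. Not.} (2023); arXiv:2107.00515.

\bibitem[Koz]{Koz} A. Kozhevnikov, Rugosit\'e des lignes de niveau des applications diff\'erentiables sur le groupe d'Heisenberg, arXiv:1110.3634.

\bibitem[Mag1]{Mag1} V. Magnani, On a general coarea inequality and applications, \emph{Ann. Acad. Sci. Fenn. Math.} 27 (2002).

\bibitem[Mag2]{Mag2} V. Magnani, Area implies coarea, \emph{Indiana Univ. Math. J.} 60 (2011).

\bibitem[MST]{MST} V. Magnani, E. Stepanov and D. Trevisan, A rough calculus approach to level sets in the Heisenberg group, \emph{J. Lond. Math. Soc.} 97 (2018).

\bibitem[MM]{MM} G. A. Margulis and G. D. Mostow, The differential of a quasi-conformal mapping of a Carnot--Carath\'eodory space, \emph{Geom. Funct. Anal.} 5 (1995).

\bibitem[Mir]{Mir} M. Miranda Jr., Functions of bounded variation on ``good'' metric spaces, \emph{J. Math. Pures Appl.} 82 (2003).

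\bibitem[NTV]{NTV} F. Nazarov, S. Treil and A. Volberg, Weak type estimates and Cotlar inequalities for Calder\'on--Zygmund operators on nonhomogeneous spaces, \emph{Int. Math. Res. Not.} (1998).

\bibitem[Pan]{Pan} P. Pansu, M\'etriques de Carnot--Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un, \emph{Ann. of Math.} 129 (1989).

\bibitem[PV]{PV} S. Petermichl and A. Volberg, Heating of the Ahlfors--Beurling operator: weakly quasiregular maps on the plane are quasiregular, \emph{Duke Math. J.} 112 (2002).

\bibitem[Sch]{Sch} A. Schioppa, Metric currents and Alberti representations, \emph{J. Funct. Anal.} 271 (2016).

\bibitem[Smi]{Smi} S. K. Smirnov, Decomposition of solenoidal vector charges into elementary solenoids, and the structure of normal one-dimensional flows, \emph{St. Petersburg Math. J.} 5 (1994).

\bibitem[Ste]{Ste} E. M. Stein, \emph{Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}, Ann. of Math. Studies 63, Princeton University Press, 1970.

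\bibitem[Vit]{Vit} D. Vittone, Lipschitz graphs and currents in Heisenberg groups, \emph{Forum Math. Sigma} 10 (2022); arXiv:2007.14286.

\bibitem[Wea]{Wea} N. Weaver, Lipschitz algebras and derivations II. Exterior differentiation, \emph{J. Funct. Anal.} 178 (2000).

\end{thebibliography}

\end{document}
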